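\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\II}{\mathbb I}
\newcommand{\FF}{\mathbb F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\CT}{\mathcal T}
\newcommand{\CG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\cSet}{\mathbf{cSet}}
\newcommand{\Ty}{\s{Ty}}
\newcommand{\Id}{\s{Id}}
\newcommand{\Path}{\s{Path}}
\newcommand{\Glue}{\s{Glue}}
\newcommand{\Equiv}{\s{Equiv}}
\newcommand{\Rep}{\s{Rep}}
\newcommand{\Kan}{\s{Kan}}
\newcommand{\refl}{\s{refl}}
\newcommand{\comp}{\s{comp}}
\newcommand{\md}{{\bigcirc}}
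\newcommand{\tot}[1]{\langle #1\rangle}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bt}{\mathbf t}

\begin{document}

\title[Conservativity of cubical type theory over HoTT]
{Conservativity of cubical type theory over HoTT and homotopy canonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cubical type theory is conservative over homotopy type theory (HoTT).
More precisely, the translation of the syntax of HoTT into the syntax of cartesian or De Morgan cubical type theory is a weak equivalence.
The theories have univalent universes, inductive types, pushouts and propositional truncations, with their judgmental computation rules.
Homotopy canonicity and the existence property for HoTT follow.
The proof is a gluing construction in cubical presheaves over the syntax of HoTT, in which a modality takes the place of a strict Rezk completion.
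\end{abstract}

\maketitle

\section{Introduction}

Voevodsky's homotopy canonicity conjecture~\cite{Voe} says that univalence creates no new natural numbers: in HoTT, every closed term of type $\mathbb N$ can be identified with a numeral.
A proof was announced by Kapulkin and Sattler~\cite{KS}, and Bocquet~\cite{Boc} gave a constructive proof by gluing over a strict Rezk completion of the syntax.
Cubical type theories~\cite{CCHM,ABCFHL} address the same concern by changing the theory.
They add an interval, Kan operations and many judgmental equalities, so that univalence becomes a theorem that computes.

Homotopy canonicity relates HoTT to computation only at closed terms of a base type.
One would like such a relation at every type and in every context: what cubical type theory proves or computes about the objects of HoTT should be available in HoTT itself.
This is the conservativity conjecture, which Kraus~\cite{Kraus} describes as one of the central open problems of the subject.
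We prove it in the following strong form.

\begin{thm}[Conservativity]\label{thm:main}
Let $\CM$ be the initial model of HoTT, let $\CK$ be the initial model of cartesian or De Morgan cubical type theory, and let $i:\CM\to\CK$ be the translation.
For every type $A$ over a context $\Gamma$ of $\CM$, and every term $t$ of type $iA$ over $i\Gamma$, there are a term $a$ of type $A$ over $\Gamma$ and a path from $ia$ to $t$.
\end{thm}

Taking $A$ to be a universe, every cubical type over $i\Gamma$ is equivalent to a type of HoTT.
Thus $i$ is a weak equivalence in the sense of Kapulkin and Lumsdaine~\cite{KL}.
A statement of HoTT with a cubical proof has a proof in HoTT, and so holds in every model of HoTT.
Two terms of HoTT that become judgmentally equal in cubical type theory are identified in HoTT, whether or not they are closed.
Since $\Gamma$ is arbitrary, all this remains true under axioms such as excluded middle or resizing.
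We also obtain homotopy canonicity and the existence property for HoTT with pushouts and truncations (Theorem~\ref{thm:canon}), which extends the theorem of~\cite{Boc}.

A natural strategy is to turn the syntax of HoTT into an equivalent cubical model.
There are two obstacles.
The usual cubical models do not present spaces~\cite{Sat}, and the Kan operations have to be stable under substitution, which the strict Rezk completion does not provide~\cite[\S7]{Boc}.
We avoid both by completing the sets of terms and leaving the model alone.
We work in cubical presheaves over $\CM$, where the terms of a type $A$ form a discrete set $|A|$.
We use a modality $\md$ that contracts $|C|$ whenever $C$ is a contractible type.
The proof then rests on three facts.
\begin{itemize}
\item Products indexed by $|A|$ preserve $\md$-connected maps, because $|A|$ is locally representable.
\item A type $A$ of HoTT determines a logical predicate on the cubical terms $t$ of $iA$, namely $\md\big((a:|A|)\times(ia\sim t)\big)$.
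Being a predicate of this form is a \emph{proposition}, by univalence in HoTT, and it is preserved by the type formers.
\item Adding a proposition to the types of a gluing model does not disturb its judgmental equalities.
\end{itemize}
An induction over $\CK$ shows that every cubical term satisfies the predicate of its type.
An induction over $\CM$ shows that the predicate assigned to $iA$ is the one determined by $A$.

We work classically, with a hierarchy of Grothendieck universes; unlike~\cite{Boc}, we make no claim of constructivity.
As in~\cite{Boc,CHS}, syntax means the initial model of an algebraic presentation.

\subsection*{Related work}

The closest conservativity result is due to Cavallo and Sattler~\cite{CS}.
It compares two cubical theories, with and without a reversal, and requires the computation rules for the Kan operations to be dropped.
Kraus~\cite{Kraus} suggests an approach to the conjecture through two-level type theory.
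Canonicity for cubical type theory is due to Huber~\cite{Hub}.
Our displayed cubical model combines the two sconing models of Coquand, Huber and Sattler~\cite{CHS}.
Gluing over a presheaf category on a second syntax is the method of~\cite{SA,BKS}.

Modalities in cubical presheaves appear in~\cite{CRS,SU}.
We take from~\cite{Boc,CCH} the idea of adjoining extension operations freely, and of evaluating the result in dimension zero.
The comparison by functional relations is a variant of the constructions in~\cite{TTS,Boc,CS}.
Restricting a presheaf model to its representable types is an idea familiar from work on the internal language conjecture~\cite{Che}.
Proofs of that conjecture, which compares HoTT with $\infty$-categories, have recently been announced~\cite{Mar,Pet}; we do not use them.

\subsection*{Outline}

Section~\ref{sec:background} fixes the theories and the ambient topos.
Section~\ref{sec:modality} constructs the modality, and Section~\ref{sec:predicates} studies the predicates determined by types of HoTT.
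Section~\ref{sec:gluing} builds the displayed cubical model, and Section~\ref{sec:strict} explains how to give it inductive types with strict rules.
Section~\ref{sec:comparison} compares it with HoTT and uses the comparison to supply those inductive types.
The main theorems are proved in Section~\ref{sec:final}.

\section{Background: type theories and cubical presheaves}\label{sec:background}

\subsection{Cofibrations and boxes}

Let $\square$ be the cartesian or the De Morgan cube category, and let $\cSet$ be its category of presheaves, with interval $\II$ and subobject classifier $\Omega$.
The cofibrations of the type theory form a sublattice $\FF\subseteq\Omega$.
It is generated by the equations $r=s$ in the cartesian case, and by $r=0$ and $r=1$ in the De Morgan case.
Both $\FF$ and $\Omega$ are closed under quantification over $\II$.
In the cartesian case $\FF=\Omega$, since a sieve on a cube is a finite union of intersections of faces and diagonals.

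A \emph{box} in a line of sets $X$ consists of $r,s:\II$, a proposition $\varphi:\Omega$, a \emph{tube} $u:(j:\II)\to\varphi\to X(j)$, and a \emph{cap} $x:X(r)$ that agrees with $u(r)$ on $\varphi$.
In the De Morgan case we require $r=0$ and $s=1$.
A \emph{solution} is an element of $X(s)$ equal to $u(s)$ on $\varphi$ and to $x$ on $r=s$.
A \emph{filler} is a section of $X$ that extends the tube and the cap.
A box has a \emph{truncation} at every $j:\II$.
In the cartesian case we replace $s$ by $j$; in the De Morgan case we reparametrize by $-\wedge j$ and add the face $j=0$.
Solving all truncations of a box gives a filler.

A family is \emph{fibrant} if it has an operation solving, over each line of its base, all boxes with $\varphi:\FF$.
It is \emph{strongly fibrant} if it has such an operation for all $\varphi:\Omega$.
It is \emph{trivially fibrant} if it has an operation extending partial elements defined on any $\varphi:\Omega$.
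This holds exactly when it is strongly fibrant and contractible~\cite[Lemma~5]{CCHM}.

\subsection{HoTT}

We present HoTT as in~\cite[\S4]{Boc}.
There are sets $\Ty_n$ of types, each type has a set of terms, and there are lifts $\s{Lift}:\Ty_n\to\Ty_{n+1}$ that preserve terms up to isomorphism.
The terms of the universe $\s U_n:\Ty_{n+1}$ are in bijection with $\Ty_n$.

The \emph{core} theory has $\Pi$-, $\Sigma$- and unit types with their $\eta$-rules, and identity types with a strict computation rule.
It also has the axioms of function extensionality and univalence, in their usual formulations as propositions.
The full theory adds the empty type, booleans, natural numbers, $W$-types, pushouts and propositional truncations.
Their eliminators reach all levels and compute strictly on point constructors.
On the path constructor of a pushout, the eliminator computes up to a specified identification.
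A model is a category with families carrying this structure, and $\CM$ is the initial model.

\subsection{Cubical type theory}\label{ssec:ctt}

Following~\cite[\S1]{CHS}, a model of cubical type theory is a category with families internal to $\cSet$.
It has the same universes, lifts, $\Pi$-, $\Sigma$- and unit types.
It also has $\Path$-types, $\Glue$-types, and an operation $\comp$ that solves the boxes of terms with $\varphi:\FF$ over any line of types.

For each of the formers $\s{Lift},\s{Unit},\Sigma,\Pi,\Path,\Glue,\s U$, an equation expresses $\comp$ by a formula, as in~\cite{CCHM} or~\cite{ABCFHL}.
We use only the following properties of these formulas.
\begin{itemize}
\item[(F1)] Each uses only $\comp$ in the arguments of the former, the term constructors and destructors of that former, and the formers earlier in the list.
The fact that it solves the box is derivable from the preceding rules.
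\item[(F2)] If $\varphi$ holds along a whole line of types $\Glue(P,\varphi\mapsto(T,e))$, then the formula derivably equals $\comp$ in $T$.
\end{itemize}

The inductive types are those of HoTT, including identity types.
Path constructors take an argument in $\II$ and have strict boundaries, and eliminators compute strictly on all constructors.
For each inductive type, $\comp$ may follow either of the two usual patterns.
\begin{description}
\item[Formal] There are additional \emph{Kan constructors}: homogeneous composition and, for identity types, coercion in the index.
Composition is expressed through these and a transport operation.
Transport solves a class of boxes with constant tube, closed under truncation, and is given by a structurally recursive clause on each constructor~\cite{CHM,CH}.
\item[Computed] This applies to types without path constructors.
Composition is given by a structurally recursive clause on the boxes whose cap and tube are all headed by the same constructor, for example $\comp(\s{suc}\circ u,\s{suc}\,x)=\s{suc}(\comp(u,x))$.
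The identity types in this pattern are Swan's, as in~\cite[\S9.1]{CCHM}.
Their constructor $(p,\varphi)$ counts as a Kan constructor, and $\refl$ is its instance with $\varphi=\top$.
\end{description}
In all cases, a Kan constructor is the end of a filler of a box whose cap and tube are its recursive arguments, or are $\refl$ in the case of $(p,\varphi)$.
The eliminator computes on it by composition in the motive over this filler.

Let $\CK$ be the initial model.
Identity types and path types are equivalent, so any model of cubical type theory is a model of HoTT in each dimension.
Here we fix proofs of the axioms, with those of the core theory using no inductive types other than identity types, and we convert path constructors to identifications.
Initiality gives the translation $i$ from $\CM$ to the zero-dimensional part of $\CK$.

\subsection{Cubical presheaves over the syntax}

Unless stated otherwise, we work internally to the category $\CE$ of presheaves on $\square\times\CM$.
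We view $\II$, $\FF$ and $\Omega$ as presheaves constant in $\CM$.
In particular, $\Omega$ is not the subobject classifier of $\CE$.

The standard constructions~\cite{CCHM,OP,LOPS,ABCFHL,CRS} apply to both classes of cofibrations.
Thus the fibrant sets, and also the strongly fibrant sets, are closed under $\Pi$, $\Sigma$, $\Path$ and $\Glue$, and are classified by univalent universes.
We write $\UU_n$ for the universes of \emph{strongly} fibrant sets.
A product of strongly fibrant sets over a fibrant set is strongly fibrant, because composition in a product only uses transport in its domain.
We reason about fibrant sets as in HoTT, writing $\sim$ for paths, $\simeq$ for equivalences and $=$ for strict equality.

The interval is tiny, which we use in the following form.

\begin{lem}[{\cite[Lemma~2.2]{CHS}}]\label{lem:tiny}
For a global set $X$ and a global family $B$ over $X^\II$, there is a global family $B_\II$ over $X$, of the same size, with the following property.
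Global sections of $B_\II\circ f$ are in bijection with global sections of $B\circ f^\II$, naturally in the global map $f:X'\to X$.
\qed
\end{lem}

Both syntaxes give models internal to $\CE$.
At a stage $(I,\Gamma)$, the model $\CM_\CE$ consists of the telescopes of $\CM$ over $\Gamma$, and $\CK_\CE$ consists of the telescopes of $\CK(I)$ over $i\Gamma$.
The translation induces $i:\CM_\CE\to\CK_\CE$.
From now on, $\Ty_n$ and $|A|$ denote the sets of closed types and closed terms of $\CM_\CE$, and $\Ty^K_n$ and $K(P)$ denote those of $\CK_\CE$.

The sets $\Ty_n$ and $|A|$ are constant in $\square$, so they are strongly fibrant and their paths are strict equalities.
For any family $X$, an element of $(a:|A|)\to X(a)$ at stage $(I,\Gamma)$ is an element of $X$ at stage $(I,\Gamma.A)$.
Hence types over $A$ are the same as functions $|A|\to\Ty_n$, and $|-|$ preserves $\Sigma$ and $\Pi$.
For the cubical syntax we have the following.
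\begin{itemize}
\item[(K1)] The family $K$ is fibrant, by $\comp$, and preserves $\Sigma$ and $\Path$.
Hence it preserves equivalences and contractibility.
Moreover $K(\Id(t,u))\simeq(t\sim u)$ and $K(\Equiv(P,Q))\simeq(P\sim Q)$.
\item[(K2)] Cubical types over $iA$ are the same as functions $|A|\to\Ty_n^K$, and
\[K(\Pi(iA,Q))\cong\big((a:|A|)\to K(Q[ia])\big).\]
\end{itemize}

\subsection{Displayed families and sconing}

A \emph{displayed family} over a model assigns a set of displayed types to each closed type, and a set of displayed terms to each displayed type and closed term.
It has a displayed version of every operation and equation.
Under a binder, the displayed argument is a function of a closed term and a displayed term over it.
The \emph{sconing} of a displayed family is a model with a strict morphism to the base.
Its contexts are contexts of the base with a family of sets over their closing substitutions, and all its operations are pointwise.
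See~\cite{BKS} and~\cite[\S4]{Boc}, and~\cite{CHS} for the cubical operations.

\section{Nullifying the contractible types}\label{sec:modality}

By a \emph{contractible type} $C$ we mean a type of HoTT, of any level, with a term of $\s{isContr}(C)$.
We write $c_0:|C|$ for its center.
A fibrant set $Y$ is \emph{null} if the constant map $Y\to(|C|\to Y)$ is an equivalence for every contractible type $C$.
By (K1) and (K2), every $K(P)$ is null, and therefore so is $\Ty^K_n$.

Let $\UU^\circ_n$ be the universe of null strongly fibrant sets.
Nullity is a strongly fibrant proposition.
So $\UU^\circ_n$ is strongly fibrant and univalent, and it is closed under $\Sigma$, $\Path$, $\Glue$ and products over fibrant sets.

A \emph{shape} $b$ is one of the following inclusions $S_b\subseteq D_b$, where $\varphi:\Omega$.
\begin{enumerate}
\item For $b=(r,\varphi)$, with $r=0$ in the De Morgan case: $D_b=\II$ and $S_b=\{j\mid\varphi\vee j=r\}$.
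\item For $b=(C,\varphi)$, with $C$ a contractible type: $D_b$ is the cone $(|C|\times\II)/(|C|\times\{0\})$, and $S_b=\{z\mid \varphi\vee z\in|C|\times\{1\}\}$.
\end{enumerate}

\begin{lem}\label{lem:shapes}
There is an operation extending, for any $Y:D_b\to\UU_n^\circ$, sections over $S_b$ to sections over $D_b$.
\end{lem}
\begin{proof}
For the first kind of shape this is filling.
For the second, fix a section $f$ over $|C|\times\{1\}$.
An extension of $f$ consists of a point $y$ over the tip of the cone and dependent paths from $y$ to each $f(c)$.
Transporting $f$ to the tip identifies the set of extensions with a fiber of a constant map.
This set is therefore contractible and strongly fibrant, so an element given on $\varphi$ extends.
\end{proof}

\begin{construction}\label{con:mod}
For a set $X$, let $\md X$ be freely generated by a map $\eta:X\to\md X$ and by an extension $k(b,u,-):D_b\to\md X$ of every map $u:S_b\to\md X$.

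We use the usual presheaf construction by normal forms~\cite{CHM,Swan}.
At each stage, an element is uniquely $\eta(x)$ or $k(b,u,z)$ with $z\notin S_b$.
Restriction along a map that sends $z$ into $S_b$ returns the corresponding value of $u$.
The set $\md X$ is a transfinite increasing union of subpresheaves, and the values of $u$ appear earlier than $k(b,u,z)$.
We call the step at which an element appears its \emph{rank}.
The construction preserves smallness, commutes with substitution, and is strictly functorial in $X$.
\end{construction}

\begin{lem}
If $X$ is a fibrant family, then $\md X$ is strongly fibrant and null.
\end{lem}
\begin{proof}
Shapes of the first kind give homogeneous composition for all $\varphi:\Omega$.
Functoriality turns transport in $X$ into transport in $\md X$.
The usual decomposition of composition into transport and homogeneous composition~\cite{CHM,ABCFHL} passes the cofibration of the box only to the latter, so $\md X$ is strongly fibrant.
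Shapes of the second kind make the fibers of the constant maps trivially fibrant.
\end{proof}

The next lemma is the only place where we use that contractible types are closed under $\Pi$ to analyse $\md$.

\begin{lem}\label{lem:induction}
Let $A$ be a type, let $X$ be a fibrant family over $|A|$, and put $Z=(a:|A|)\to\md X(a)$.
For any $Y:Z\to\UU^\circ_n$, every section of $Y$ along the map $x\mapsto\eta\circ x$ extends to a section over $Z$.
\end{lem}
\begin{proof}
We argue externally, over an arbitrary base presheaf.
Exponentiation by $|A|$ is evaluation at $(I,\Gamma.A)$.
It therefore preserves colimits and fixes $\II$ and $\Omega$.
It follows that for any family of shapes $b(a)$ there is a shape $b'$ with
\[D_{b'}\cong\big((a:|A|)\to D_{b(a)}\big),\qquad S_{b'}\cong\big((a:|A|)\to S_{b(a)}\big),\]
naturally in the stage.
Indeed, if $b=(r,\varphi)$ we take $b'=b$.
If $b(a)=(C(a),\varphi)$ we take $b'=(\Pi(A,C),\varphi)$, where $\Pi(A,C)$ is contractible by function extensionality.

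An element of $Z$ at $(I,\Gamma)$ is an element of $\md X$ at $(I,\Gamma.A)$, so it has a rank and a normal form.
It is either $\eta\circ x$, or $w(z)$ for unique $b$, $u$ and $z\in D_{b'}\setminus S_{b'}$, where
\[w:D_{b'}\to Z,\qquad w(z)=\lambda a.\,k(b(a),u(a),z(a)).\]
On $S_{b'}$, the map $w$ is given by $u$ and takes values of smaller rank.

We define a section $\sigma$ by recursion on rank.
On $\eta\circ x$ it is prescribed.
On $w(z)$, we apply Lemma~\ref{lem:shapes} to the family $Y\circ w$ and the section $\sigma\circ w$ over $S_{b'}$, and evaluate the result at $z$.
This is natural in the stage.
If a restriction keeps $z$ outside $S_{b'}$, we use the naturality of the operation of Lemma~\ref{lem:shapes}.
Otherwise we use the fact that it extends the given section.
\end{proof}

We recall from~\cite[\S1]{RSS} what we need about modalities.
A set is \emph{modal} if $\eta$ is an equivalence, and \emph{connected} if its image under $\md$ is contractible.
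A map is modal or connected if all its fibers are.
Modal sets are closed under products, sums and path sets.
Connected maps and modal maps form an orthogonal factorization system, stable under pullback.
A map is connected if and only if sections of modal families extend along it, and then restriction of sections is an equivalence.

\begin{prop}\label{prop:modality}
The operation $\md$ is a modality on fibrant sets, with the following properties.
\begin{enumerate}
\item Null strongly fibrant sets are modal, and modal sets are null.
\item If $C$ is a contractible type, then $|C|$ is connected.
\item\label{it:choice} A product over $|A|$ of connected maps is connected.
\end{enumerate}
\end{prop}
\begin{proof}
With $A$ the unit type, Lemma~\ref{lem:induction} is an induction principle for $\md X$.
If $Y$ is null and strongly fibrant, it gives a retraction of $\eta:Y\to\md Y$, and also a homotopy making this retraction an inverse.
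This applies to the path sets of $\md X$, so $\md$ is a modality, and (1) follows.
The map $\eta:|C|\to\md|C|$ is homotopic to a constant by nullity, which gives (2) by induction.

For general $A$, the lemma says that the product of the maps $\eta:X(a)\to\md X(a)$ is connected.
If each $X(a)$ is connected, its codomain is contractible, so its domain is connected.
Applying this to fibers gives (3).
\end{proof}

\begin{lem}\label{lem:extract}
Let $X$ be a global set.
If $\md X$ has a global element, then so does $X$.
\end{lem}
\begin{proof}
Global elements are elements at the terminal object of $\square\times\CM$.
Every $S_b$ has an element at this stage, namely $r$ or $(c_0,1)$.
So an element $k(b,u,z)$ yields an element of smaller rank, and we eventually reach some $\eta(x)$.
\end{proof}

\section{Predicates presented by types of HoTT}\label{sec:predicates}

\subsection{Predicates}

A \emph{predicate} on $P:\Ty^K_n$ is a map $P^\bullet:K(P)\to\UU^\circ_n$.
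Let $\CT_n$ be the fibrant set of pairs $\bP=(P,P^\bullet)$.
The \emph{total set} of $\bP$ is $\tot\bP=(t:K(P))\times P^\bullet(t)$.

Let $Q$ be a cubical type over $P$, with a predicate $Q^\bullet(\bt)$ on $Q[t]$ for each $\bt=(t,x)$ in $\tot\bP$.
We use the standard predicates
\[\Pi^\bullet(f)=(\bt:\tot\bP)\to Q^\bullet(\bt)(f\,t),\qquad
\Sigma^\bullet(t,u)=(x:P^\bullet(t))\times Q^\bullet(t,x)(u).\]
For a path $p$, let $\Path^\bullet(x,y)(p)$ be the set of dependent paths from $x$ to $y$ over $p$.
For an identification $q$, let $\Id^0(x,y)(q)$ be $\Path^\bullet(x,y)$ at the path associated with $q$.
The constant path is an element $\refl^0$ of $\Id^0(x,x)(\refl)$.
The unit type has the constant predicate $1$, and $\s{Lift}$ does not change predicates.
These formers define predicates $\s{isContr}^\bullet$, $\s{isEquiv}^\bullet$ and $\Equiv^\bullet$, using either $\Path^\bullet$ or $\Id^0$.
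The following computation is as in~\cite[\S6.1]{Boc}.

\begin{lem}\label{lem:ua}
Over an equivalence $f$, the set $\s{isEquiv}^\bullet(f^\bullet)$ is equivalent to the statement that each $f^\bullet_t:P^\bullet(t)\to Q^\bullet(f\,t)$ is an equivalence.
The total set of $\Equiv^\bullet(\bP,\bQ)$ is equivalent to $\bP\sim\bQ$.
\end{lem}
\begin{proof}
If $P$ is contractible, so are $K(P)$ and its path sets.
Then $\s{isContr}^\bullet(P^\bullet)$ is equivalent to $(t:K(P))\to\s{isContr}(P^\bullet(t))$.
Apply this to the fibers of $f$, and contract the pairs $(u,q:f\,t\sim u)$ to the constant path.
This gives the first claim.
The second follows from (K1) and the univalence of $\UU^\circ_n$.
\end{proof}

\subsection{Presentations and correspondences}

\begin{defi}
Let $A:\Ty_n$, and let $\bA=(iA,A^\bullet)$ be in $\CT_n$.
A \emph{presentation} of $A^\bullet$ by $A$ is a section $\rho:(a:|A|)\to A^\bullet(ia)$ such that the map
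\[\hat\rho:|A|\to\tot\bA,\qquad a\mapsto(ia,\rho(a))\]
is connected.

A \emph{correspondence} between $A$ and $A^\bullet$ is a relation $R:(a:|A|)\to A^\bullet(ia)\to\UU_n$ such that each set $(x:A^\bullet(ia))\times R(a,x)$ is contractible, and the centers form a presentation $\rho$.
\end{defi}

By univalence, correspondences are equivalent to presentations, with $R(a,x)\simeq(\rho(a)\sim x)$.
We use relations because they will satisfy strict $\beta$- and $\eta$-rules.

A presentation is a factorization of $i:|A|\to K(iA)$ as a connected map followed by a modal map.
Hence the set of pairs $(A^\bullet,\rho)$ is contractible.
Its center defines a map
\[Y:\Ty_n\to\CT_n,\qquad Y(A)=\Big(iA,\ \lambda t.\,\md\big((a:|A|)\times(ia\sim t)\big)\Big).\]
A predicate on $iA$ is presented by $A$ exactly when it is identified with the predicate of $Y(A)$.

\begin{lem}\label{lem:pisigma}
Let $R_A$ be a correspondence between $A$ and $A^\bullet$.
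Let $B:|A|\to\Ty_n$, and let $B^\bullet(\bt)$ be a predicate on $(iB)[t]$ for each $\bt:\tot\bA$.
For $r:R_A(a,x)$, let $R_B(r)$ be a correspondence between $B(a)$ and $B^\bullet(ia,x)$.
Then the following are correspondences for $\Pi(A,B)$ and $\Sigma(A,B)$:
\begin{align*}
R_\Pi(f,g)&=\forall a\,x\,(r:R_A(a,x))\to R_B(r)(f\,a,\,g(ia,x)),\\
R_\Sigma((a,b),(x,y))&=(r:R_A(a,x))\times R_B(r)(b,y).
\end{align*}
\end{lem}
\begin{proof}
The pairs $(x,r)$ can be contracted to their center.
For $\Sigma$, the contractibility condition is then clear, and the centers give the composite
\[(a:|A|)\times|B(a)|\ \to\ (a:|A|)\times\tot{\mathbf B(\hat\rho a)}\ \to\ (\bt:\tot\bA)\times\tot{\mathbf B(\bt)}.\]
The first map is fiberwise connected, and the second is a pullback of $\hat\rho$.

For $\Pi$, since $\hat\rho$ is connected and predicates are modal, restriction gives
\[\Pi^\bullet(h)\simeq\big((a:|A|)\to B^\bullet(\hat\rho a)(h(ia))\big).\]
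So the set of $g$ related to $f$ is a product of contractible sets.
By (K2), the total set of $\Pi^\bullet$ is equivalent to $(a:|A|)\to\tot{\mathbf B(\hat\rho a)}$.
Under this equivalence the centers give the product of the presentations by the types $B(a)$.
It is connected by Proposition~\ref{prop:modality}(\ref{it:choice}).
\end{proof}

The unit type and $\s{Lift}$ have evident correspondences.

\subsection{Descent}

For $\bP:\CT_n$ and $P:\Ty^K_n$, define
\[\Rep(\bP)=\md\big((A:\Ty_n)\times(Y(A)\sim\bP)\big),\qquad
V_n(P)=(P^\bullet:K(P)\to\UU^\circ_n)\times\Rep(P,P^\bullet).\]
We call $\bP$ \emph{representable} if $\Rep(\bP)$ is inhabited.
The map $Y$ lifts to a map $\iota:\Ty_n\to(P:\Ty^K_n)\times V_n(P)$.
It is connected, being the total map of a family of units $\eta$.

\begin{lem}\label{lem:invariant}
There is a map $|\Equiv(A,B)|\to(Y(A)\sim Y(B))$.
\end{lem}
\begin{proof}
First let $p:E\to A$ be an equivalence of HoTT such that $|E|\to|A|$ is connected.
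Write $Y(A)=(iA,A^\bullet)$.
The predicate $A^\bullet\circ ip$ has total set equivalent to $\tot{Y(A)}$, so $E$ presents it through $|E|\to|A|\to\tot{Y(A)}$.
Hence $Y(E)\sim(iE,A^\bullet\circ ip)\sim Y(A)$, where the second path comes from univalence in $\CK$.

For an arbitrary equivalence $e$, take $E=(a:A)\times(b:B)\times\Id(e\,a,b)$.
Both projections are equivalences.
On terms, their fibers have the form $|C|$ with $C$ contractible, so the first case applies to both.
\end{proof}

\begin{prop}\label{prop:descent}
Each $V_n(P)$ is strongly fibrant and null.
Thus $V_n$ is a predicate on $\s U_n$, and $\iota$ is a presentation of it.
\end{prop}
\begin{proof}
Strong fibrancy follows from that of $\UU^\circ_n$ and $\Rep$.
The path sets of $V_n(P)$ are modal, because equivalences between modal sets form a modal set.
So the constant map $V_n(P)\to(|C|\to V_n(P))$ is an embedding.
It remains to inhabit, for each $F:|C|\to V_n(P)$, the modal set $(c:|C|)\to F(c_0)\sim F(c)$.

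Identify $V_n(P)$ with the set of triples $(\bQ,\ m:\Rep(\bQ),\ p:Q\sim P)$.
The pullback of $\iota$ is a connected map from $(B:\Ty_n)\times(iB\sim P)$ to this set.
By Proposition~\ref{prop:modality}(\ref{it:choice}), we may assume that $F$ factors through it.
The first component of $F$ is then $Y\circ B$ for some $B:|C|\to\Ty_n$.

Transport in HoTT gives a term of $\Equiv(B(c_0),B(c))$ for each $c$.
By Lemma~\ref{lem:invariant}, we can deform $F$ so that its first component is a constant $\bQ$.
Its other components are now maps from $|C|$ to the null sets $\Rep(\bQ)$ and $Q\sim P$.
They are homotopic to constants, and so is $F$.
\end{proof}

\begin{lem}\label{lem:id}
Fix a correspondence between $A$ and $A^\bullet$, and a related pair $(a,x)$.
For all related pairs $(b,y)$ there is a correspondence between $\Id(a,b)$ and $\Id^0(x,y)$.
When $(b,y)$ is the given pair, with the same witness, it relates $\refl$ to $\refl^0$.
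\end{lem}
\begin{proof}
We may assume $x=\rho(a)$, and it suffices to give presentations for $y=\rho(b)$.
The family $(t,y)\mapsto V_n(\Id(ia,t))$ over $\tot\bA$ is modal by Proposition~\ref{prop:descent}.
At $\hat\rho(b)$ it has the element given by $\iota(\Id(a,b))$.
Since $\hat\rho$ is connected, these elements extend to a section.
We obtain predicates $E(t,y)$ on $\Id(ia,t)$ such that $\Id(a,b)$ presents $E(\hat\rho b)$.

By Lemma~\ref{lem:pisigma}, the contractible type $(b:A)\times\Id(a,b)$ presents the predicate
\[(t,q)\mapsto(y:A^\bullet(t))\times E(t,y)(q).\]
It also presents the constant predicate $1$, by Proposition~\ref{prop:modality}(2).
So all these sets are contractible.
The sets $(y:A^\bullet(t))\times\Id^0(x,y)(q)$ are contractible as well.

At $(t,q)=(ia,\refl)$, each of the two families in $y$ has a distinguished element over $y=x$: the image of $\refl$, and $\refl^0$.
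There is therefore a fiberwise equivalence matching these elements.
As the pairs $(t,q)$ form a contractible set, it extends to $E(t,y)(q)\simeq\Id^0(x,y)(q)$.
\end{proof}

\begin{prop}\label{prop:rep}
Each $\Rep(\bP)$ is a proposition.
Representability is preserved by $\s{Lift}$, $\s{Unit}$, $\Sigma$, $\Pi$, $\Path^\bullet$ and $\Id^0$.
\end{prop}
\begin{proof}
We use repeatedly that, to inhabit a modal set, we may assume that a representable $\bP$ is some $Y(A)$.

For the first claim, it thus suffices to show that $(B:\Ty_n)\times(Y(A)\sim Y(B))$ is connected.
The type $\Equiv(A,B)$ is built with $\Pi$, $\Sigma$ and $\Id$, and the terms in it are built from variables by operations that preserve relatedness.
By Lemmas~\ref{lem:pisigma} and~\ref{lem:id}, it presents $\Equiv^\bullet(Y(A),Y(B))$.
By Lemma~\ref{lem:ua}, we get a connected map
\[(B:\Ty_n)\times|\Equiv(A,B)|\ \to\ (B:\Ty_n)\times(Y(A)\sim Y(B)).\]
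By univalence in HoTT, its domain is the set of terms of a contractible type.
So the domain is connected, and hence so is the codomain.

For $\Pi$ and $\Sigma$, assume that the base is $Y(A)$ and that all $\bQ(\bt)$ are representable.
By Proposition~\ref{prop:modality}(\ref{it:choice}), we may assume given $B:|A|\to\Ty_n$ and paths $Y(B(a))\sim\bQ(\hat\rho a)$.
By (K2), their first components form a path $iB\sim Q$ of cubical types over $iA$.
By path induction we may assume that it is constant.
Then $B(a)$ presents $Q^\bullet(\hat\rho a)$, and Lemma~\ref{lem:pisigma} applies.

For $\Path^\bullet$, path induction reduces to a constant line of types, which we may take to be $Y(A)$.
Since $\hat\rho$ is connected, we may take the endpoints to be $\hat\rho(a)$ and $\hat\rho(b)$.
Univalence in $\CK$ identifies $(\Path,\Path^\bullet)$ with $(\Id,\Id^0)$, and Lemma~\ref{lem:id} applies to the latter.
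The cases of $\s{Lift}$ and $\s{Unit}$ are immediate.
\end{proof}

\section{The displayed cubical family}\label{sec:gluing}

For a line $\bP:\II\to\CT_n$, let $\s{Comp}(\bP)$ be the set of operations that solve the boxes in $j\mapsto\tot{\bP(j)}$ with $\varphi:\FF$, and whose first component is the operation $\comp$ of $\CK$.
Lemma~\ref{lem:tiny} gives a family $\Kan=\s{Comp}_\II$ over $\CT_n$.
Elements of $\Kan(\bP(j))$, for all $j$, determine an element of $\s{Comp}(\bP)$, and likewise for every reparametrization of the line.

\begin{lem}\label{lem:lift}
Consider a box in $j\mapsto\tot{\bP(j)}$, a filler $\ell$ of the underlying box in $K$, and $\psi:\Omega$.
Given on $\psi$ a filler of the box over $\ell$, there is a solution over $\ell$ that agrees on $\psi$ with the end of this filler.
\end{lem}
\begin{proof}
Compose in the strongly fibrant line $j\mapsto P^\bullet(j)(\ell(j))$.
The tube is given on $\varphi$ by the box and on $\psi$ by the partial filler.
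\end{proof}

\begin{lem}\label{lem:kan}
The family $\Kan$ is trivially fibrant.
\end{lem}
\begin{proof}
We need a global operation extending $\kappa:\psi\to\Kan(\bP)$.
By Lemma~\ref{lem:tiny}, we may start from a line $(\bP(j),\psi(j),\kappa(j))$.
We must then give an element of $\s{Comp}(\bP)$ that agrees on $\forall j.\psi(j)$ with the one determined by $\kappa$.
On this proposition, $\kappa$ solves all truncations of any box, so it gives a filler over the filler of $\CK$.
Apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{construction}\label{con:G}
We define a displayed family $\CG$ over $\CK_\CE$, for now without inductive types.
A displayed type over $P:\Ty^K_n$ is a triple
\[(P^\bullet,\quad \kappa:\Kan(P,P^\bullet),\quad m:\Rep(P,P^\bullet)).\]
A displayed term over $t$ is an element of $P^\bullet(t)$.
The displayed $\comp$ is determined by the components $\kappa$.

For $\s{Lift},\s{Unit},\Sigma,\Pi$ and $\Path$ we use the predicates of Section~\ref{sec:predicates}.
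Their term operations and equations are those of the ambient sets, and Proposition~\ref{prop:rep} provides $m$.

For $\Glue(P,\varphi\mapsto(T,e))$ we use the ambient $\Glue$-types, as in~\cite{CHS}:
\[\Glue^\bullet(g)=\Glue\big(P^\bullet(\s{unglue}\,g),\ \varphi\mapsto(T^\bullet(g),e^\bullet_g)\big).\]
Here $e^\bullet_g$ is an equivalence by Lemma~\ref{lem:ua}.
This predicate equals $T^\bullet$ on $\varphi$ and has the required term operations.
Ungluing is an equivalence both in $\CK$ and on predicates, so it identifies the glued pair with $\bP$ in $\CT_n$.
The set $\Rep$ of the glued pair is therefore an inhabited, strongly fibrant proposition.
We choose $m$ by extending the component of $T$ from $\varphi$.

For the universe, $\s U_n^\bullet(P)$ is the set of displayed types over $P$.
By Lemma~\ref{lem:kan}, it is strongly fibrant and equivalent to $V_n(P)$.
By Proposition~\ref{prop:descent}, it is a predicate presented by $\s U_n$, which provides $m$.

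It remains to define the components $\kappa$, which we do in the order of Section~\ref{ssec:ctt}.
By Lemma~\ref{lem:tiny}, it suffices to give an element of $\s{Comp}$ for each line of displayed arguments of the former.
We take the displayed interpretation of the formula for $\comp$.
By (F1), this uses only structure already defined and solves the box.
It lies over $\comp$ because the computation rule holds in $\CK$.
The displayed computation rule then holds by construction.
Finally, (F2) and the naturality in Lemma~\ref{lem:tiny} show that the component $\kappa$ of a $\Glue$-type equals that of $T$ on $\varphi$.
So the displayed $\Glue$-type equals the displayed type $T$ on $\varphi$, in all three components.
\end{construction}

\section{Strict rules for inductive types}\label{sec:strict}

We now replace inductive types that compute up to paths by equivalent ones that compute strictly.
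The tool is a cofibrant replacement of algebras.
A \emph{signature} below is a list of constructors for an indexed family of sets, with boundary equations as in Section~\ref{ssec:ctt}.
For displayed constructors, the arguments in the base are among the non-recursive arguments.

\begin{lem}\label{lem:replace}
For every algebra $T^0$ of a signature, there are an algebra $T^*$ and a map of algebras $T^*\to T^0$ with trivially fibrant fibers, with the following property.
Every trivially fibrant family over $T^*$ that is equipped with displayed constructors has a section strictly preserving the constructors.
\end{lem}
\begin{proof}
Let $F$ be the inductive family over $T^0$ with the following generators.
For each constructor $c$, elements of $F$ over its recursive arguments give an element over the value of $c$, subject to the boundary equations of $c$.
For $\varphi:\Omega$ and $u:\varphi\to F(z)$, there is an element $\s{ext}(\varphi,u):F(z)$ equal to $u$ on $\varphi$.
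This family is built from normal forms, as in Construction~\ref{con:mod}.
Let $T^*$ be its total set.
Sections are defined by recursion, using the extension operation of the target family in the case of $\s{ext}$.
\end{proof}

Let $Z$ be a strongly fibrant family over $T^*$ with displayed constructors $c_Z$.
A \emph{weak section} is a section $\sigma$ with paths from $c_Z(\sigma\circ\vec x)$ to $\sigma(c(\vec x))$ for all point constructors $c$.
For the path constructor of a pushout, we also require a square compatible with these paths.

\begin{lem}\label{lem:weak}
Suppose that the signature has only point constructors.
Then every weak section $\sigma$ is homotopic to a strict section.
On constructors without recursive arguments, the homotopy is the given path.
\end{lem}
\begin{proof}
The family $Q(x)=(y:Z(x))\times(y\sim\sigma(x))$ is trivially fibrant.
Given recursive arguments $(\vec y,\vec h)$, interpret $c$ by $c_Z(\vec y)$ with the path
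\[c_Z(\vec y)\sim c_Z(\sigma\circ\vec x)\sim\sigma(c(\vec x)).\]
The first step comes from $\vec h$, and we omit it if there are no recursive arguments.
Apply Lemma~\ref{lem:replace} to $Q$.
\end{proof}

Consider an inductive type of $\CK$, with a displayed motive and displayed methods in $\CG$.
Let $Z(t,x)$ be the predicate of the motive at $(t,x)$, evaluated at the term $\s{elim}(t)$ of $\CK$.
Since $\s{elim}$ computes strictly, the methods give displayed constructors on $Z$.
A \emph{weak eliminator} is a weak section of this family.

\begin{prop}\label{prop:strict}
Let $T$ be an inductive type former of cubical type theory.
Suppose given, globally and for all displayed parameters, a displayed type $T^0$ over $T$ with displayed point and path constructors and with weak eliminators.
Then $\CG$ has a displayed version $T^*$ of $T$, with all its operations and equations.
It has an equivalence to $T^0$ that preserves the point and path constructors.
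\end{prop}
\begin{proof}
We interpret each Kan constructor in $T^0$ by composing in the predicate $T^0$ over the associated filler in $\CK$.
This satisfies the boundary equations, so $T^0$ is an algebra for all displayed constructors.
Let $T^*$ be given by Lemma~\ref{lem:replace}.
It is strongly fibrant and equivalent to $T^0$, hence null and representable.
By univalence it is identified with $T^0$, together with the point and path constructors, so it also has weak eliminators.

\emph{Composition.}
For $x$ in $T^*$, let $Q(x)$ be the set of operations that solve the relevant boxes with cap $x$, over all lines of displayed parameters and indices, above the corresponding operation of $\CK$.
The relevant boxes are the transport boxes in the formal pattern, and all boxes with $\varphi:\FF$ in the computed pattern.
They are closed under truncation.
So a partial element of $Q(x)$ gives partial fillers, and $Q(x)$ is trivially fibrant by Lemma~\ref{lem:lift}.

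In the formal pattern, the displayed recursive clauses for transport are displayed constructors on $Q$.
Lemma~\ref{lem:replace} gives a transport satisfying these clauses, and we define composition from it by the formula of the theory.

In the computed pattern, consider a box with cap $c(\vec x)$.
Let $\psi$ be the proposition that its whole tube is headed by $c$.
The head of a normal form changes only under restrictions in $\square$, since all reductions are governed by propositions in $\Omega$.
Hence $\psi$ belongs to $\Omega$.
On $\psi$, the arguments of $c$ are uniquely determined along the box, and the underlying box in $\CK$ is also headed by $c$.
There the displayed clause, applied to the operations given for the recursive arguments, solves the box and its truncations above $\comp$.
Lemma~\ref{lem:lift} extends this solution from $\psi$.
This defines displayed constructors on $Q$, and Lemma~\ref{lem:replace} gives a composition satisfying the clauses.

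In both patterns, Lemma~\ref{lem:tiny} turns the composition into the component $\kappa$ of $T^*$.

\emph{Elimination.}
Let $\sigma$ be a weak eliminator, and now let $Q(x)=(y:Z(x))\times(y\sim\sigma(x))$.
We lift to $Q$ each clause that the strict eliminator must satisfy.
For point constructors we proceed as in Lemma~\ref{lem:weak}.
For the path constructor of a pushout we use the given square.
For the path constructor of a truncation, the motive is a family of propositions, so the required square exists.

For a Kan constructor, let $\ell$ be its filler in $T^*$.
The clause is the end of a filler $y$ in $Z$ over $\ell$, given by the displayed composition of the motive.
The recursive arguments, or the path for $\refl$, provide paths $y(j)\sim\sigma(\ell(j))$ on the cap and the tube.
Composing in this line of path sets gives a path at the end, with the required boundary.
Lemma~\ref{lem:replace} gives a section of $Q$, whose first component is the strict eliminator.
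\end{proof}

The computed pattern is the reason for strong fibrancy: in the De Morgan case, the proposition $\psi$ above need not belong to $\FF$.

Proposition~\ref{prop:strict} applies at once to identity types.
The predicate $\Id^0$ is representable by Proposition~\ref{prop:rep}, and it has a component $\kappa$ by Lemma~\ref{lem:kan}.
The set of pairs of a displayed endpoint and a displayed identification, taken with their underlying terms, is contractible.
So $\Id^0$ has weak eliminators.
From now on $\CG$ has identity types, and in particular it interprets the core of HoTT.

\section{Comparison with HoTT}\label{sec:comparison}

Let $\CM'$ be the pullback along $i:\CM_\CE\to\CK_\CE$ of the sconing of $\CG$.
A closed type of $\CM'$ is a type $A$ of HoTT with a displayed type over $iA$.
A closed term is a pair $(a,x)$ with $x:A^\bullet(ia)$.
We build a displayed family $\mathcal R$ over $\CM'$.
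Its displayed types are the correspondences $R$, and its displayed terms over $(a,x)$ are the elements of $R(a,x)$, which we call \emph{witnesses}.

\begin{lem}\label{lem:prop}
If a closed type of $\CM'$ is a proposition in $\CG$, then any correspondence on it relates every $a$ to every $x:A^\bullet(ia)$.
\end{lem}
\begin{proof}
Both $K(iA)$ and $\tot\bA$ are propositions, so the fiber $A^\bullet(ia)$ is a proposition.
Now use $R(a,x)\simeq(\rho(a)\sim x)$.
\end{proof}

\subsection{The core theory}

\begin{prop}\label{prop:core}
The family $\mathcal R$ interprets the core of HoTT.
\end{prop}
\begin{proof}
For $\Pi$ and $\Sigma$ we use Lemma~\ref{lem:pisigma}; the term operations and their equations are those of ambient products and sums.
The unit type and $\s{Lift}$ are immediate.

For the universe, the relation between $A$ and a displayed type $(A^\bullet,\kappa,m)$ is the set of correspondences between $A$ and $A^\bullet$.
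For fixed $A$, the predicates with a correspondence form a contractible set.
So do the components $\kappa$ and $m$ over its center, by Lemma~\ref{lem:kan} and Proposition~\ref{prop:rep}.
The centers form the presentation $\iota$ of Proposition~\ref{prop:descent}.
Witnesses for terms of the universe are thus displayed types of $\mathcal R$, as required.

For identity types, take the correspondences of Lemma~\ref{lem:id} and transfer them along $\Id^*\to\Id^0$.
Replace them using Lemma~\ref{lem:replace}, for the signature whose only constructor is the witness for $\refl$.
By Lemma~\ref{lem:weak}, it suffices to interpret $\s J$ with a weak computation rule.

Fix the related starting points.
Let $S$ be the set of tuples consisting of related endpoints and related identifications, with their witnesses.
It is equivalent to $|(b:A)\times\Id(a,b)|$, so it is connected, and it has a base point $s_0$ given by $\refl$.
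Forgetting the terms of HoTT gives a map $g:S\to S'$, where $S'$ is the contractible set of endpoints and identifications in the sconing of $\CG$.

Let $Z$ be the modal family over $S'$ obtained by evaluating the predicate of the motive at the term $\s J$ of $\CK$.
Since $g$ is connected and $S'$ is contractible, evaluation at $s_0$ is an equivalence from the sections of $Z\circ g$ to $Z(g(s_0))$.
We have two such sections.
One applies the presentation of the motive to the term $\s J$ of HoTT, and the other is the displayed $\s J$ of $\CG$.
The witness for the method identifies them at $s_0$.
This identification therefore extends to a homotopy, which is the required weak section.

The types of the axioms of function extensionality and univalence are now interpreted.
They are propositions, so Lemma~\ref{lem:prop} provides their witnesses.
\end{proof}

\subsection{The other inductive types}

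Let $T$ be one of the remaining inductive types, at level $n$.
The core theory can express the following notions.
An \emph{algebra} is a type in $\s U_n$ with the constructors of $T$.
For a motive $Z$ with methods over an algebra, $\s{Sect}(Z)$ is the type of dependent functions together with their computation identifications.
For truncations we omit the higher computation rule, which holds automatically.
An algebra is \emph{$m$-inductive} if $\s{Sect}(Z)$ is contractible for all motives in $\s U_m$.

We use two standard facts~\cite{AGS,Soj}.
An algebra that has an eliminator into $\s U_m$ with its computation identifications is $m$-inductive, since identifications between sections are themselves sections of a motive.
By univalence, the type of $n$-inductive algebras is a proposition, since any two of them are uniquely equivalent.

For pushouts, we define the square in $\s{Sect}(Z)$ by identity induction on the computation identifications of the point constructors.
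When these are $\refl$, it reduces to the type of the computation axiom.
In cubical type theory, all these notions are equivalent to their versions with path types.

\begin{prop}\label{prop:Gfull}
The family $\CG$ interprets all of cubical type theory.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:core}, each closed type of the core theory presents its interpretation in $\CG$.
Apply this to the type of functions from parameters to algebras.
The former $T$ with its constructors is a term of this type in $\CM$.
The presentation sends it to a related displayed algebra $T^0$ over its translation.

Next, for each $m$, the statement that this algebra is $m$-inductive has a correspondence, and it has a proof in $\CM$.
So $T^0$ is $m$-inductive in $\CG$.
We convert identifications to paths in $\CG$.
The underlying algebra in $\CK$ is then path-equal to $T$ with its cubical constructors, and we transport $T^0$ along this path.

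For any displayed motive, both $K(\s{Sect}(Z))$ and the total set of its predicate are contractible.
So the predicate is inhabited at every term, in particular at the eliminator of $\CK$ with its constant computation paths.
An element there is a weak eliminator, and Proposition~\ref{prop:strict} applies.
\end{proof}

The model $\CM'$ is now a model of the whole of HoTT.

\begin{prop}\label{prop:Rfull}
The family $\mathcal R$ interprets all of HoTT.
\end{prop}
\begin{proof}
The former $T$ gives a closed term of $\CM'$ whose type says that there is an $n$-inductive algebra for all parameters.
This type belongs to the core theory and is a proposition.
By Lemma~\ref{lem:prop}, the term has a witness.
This gives, for all related parameters, a correspondence between $T$ and $T^*$ with witnesses for the constructors.

Replace this correspondence using Lemma~\ref{lem:replace}, for the signature of witnesses of the point constructors.
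The new relation is identified with the old one, together with these witnesses.
We transport the witness for the path constructor, if there is one, along this identification.

Now take a motive and methods in $\mathcal R$.
The eliminator of $\CM'$, with $\refl$ on point constructors and with the computation axiom, is a term of the contractible type $\s{Sect}(Z)$.
By Lemma~\ref{lem:prop}, it has a witness.
This consists of a section $\sigma$ of the relation of the motive, witnesses for the identifications $\refl$, and, for pushouts, a witness for the computation axiom.

We claim that a witness for $\refl$, between two witnesses $r,r':R(a,x)$, amounts to a path $r\sim r'$.
Fix $a$, $x$ and $r$.
The tuples of an endpoint $y$, a witness $r':R(a,y)$, a displayed identification $q$ over $\refl$, and a witness relating $\refl$ to $q$ form a contractible set.
The pairs $(y,q)$ also form a contractible set.
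So the fiber over $(x,\refl^\bullet)$ is contractible, which gives the claim, with the canonical witness corresponding to the constant path.

Thus $\sigma$ is a weak section for the point constructors, and Lemma~\ref{lem:weak} gives a strict section $\sigma'$.
It remains to treat the computation axiom for pushouts.
Their point constructors have no recursive arguments, so on them the homotopy $\sigma'\sim\sigma$ consists of the computation paths of $\sigma$.
It therefore identifies $\sigma'$, with constant computation paths, with $\sigma$ and its computation paths.
We transport the witness for the axiom along this identification.
\end{proof}

\section{Conservativity and homotopy canonicity}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Abstracting over $\Gamma$ with $\Pi$-types, we may assume that $A$ and $t$ are closed.

By Proposition~\ref{prop:Gfull}, the sconing of $\CG$ is a model of cubical type theory in $\CE$.
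Evaluation at the empty context of $\CM$ preserves limits and exponentials by constant presheaves.
It therefore gives a model in $\cSet$, lying over the model of telescopes of $\CK$.
By initiality, $\CK$ maps to it, and closed types and terms are sent to elements lying over themselves.
We obtain a global predicate $(iA)^\bullet$ and a global element $t^\bullet:(iA)^\bullet(t)$.

By Proposition~\ref{prop:Rfull}, the global elements of the sconing of $\mathcal R$ form a model of HoTT, so $\CM$ maps to it.
The induced morphism from $\CM$ to the sconing of $\CG$ agrees with the one through $\CK$, by initiality.
Hence there is a global correspondence between $A$ and $(iA)^\bullet$.
By uniqueness of presentations,
\[(iA)^\bullet(t)\ \simeq\ \md\big((a:|A|)\times(ia\sim t)\big).\]
The element $t^\bullet$ and Lemma~\ref{lem:extract} now give a global element of $(a:|A|)\times(ia\sim t)$.
This is a closed term $a$ of HoTT together with a path from $ia$ to $t$ in $\CK$.
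\end{proof}

\begin{thm}[Homotopy canonicity and the existence property]\label{thm:canon}
In $\CM$, every closed term of $\mathbb N$ is identified with a numeral, and every closed boolean is identified with $\s{true}$ or $\s{false}$.
If the truncation of a closed type $A$ has a closed term, then so does $A$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:main}, it suffices to prove the same statements, with paths, for the cartesian theory $\CK$.
This is a sconing argument as in~\cite{CHS}; we indicate how it covers all our type formers.
Recall that fibrancy and strong fibrancy coincide in the cartesian case.

Repeat Construction~\ref{con:G} and Proposition~\ref{prop:strict} in $\cSet$, over $\CK$ itself, with predicates valued in $\UU_n$ and with no component $m$.
Those proofs mention nullity and representability only to show that they are preserved, so they apply unchanged.
We need only supply the algebras $T^0$.

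For identity types we take $\Id^0$.
For $W$-types we take the fibrant indexed $W$-type generated by the displayed constructor.
For the others, form the corresponding inductive type in $\cSet$ on the total sets of the parameters.
It maps to $K(T)$, preserving the point and path constructors, and we let $T^0$ be the family of homotopy fibers of this map.
The total set of $T^0$ is equivalent to the inductive type as an algebra, so $T^0$ has weak eliminators.

By initiality, each closed term $t$ of $T$ gives a global element of $T^0(t)$.
For natural numbers and booleans, this is a numeral or a truth value, together with a path to $t$.
For a truncation, it gives a zero-dimensional element of the truncation of $\tot\bA$ in $\cSet$.
Induction on this element, as in Lemma~\ref{lem:extract}, gives a global element of $\tot\bA$, and hence a closed term.
\end{proof}

\section{Future work}

We have treated a fixed list of higher inductive types, with the same list on both sides.
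Lemma~\ref{lem:replace} is not specific to this list, and we expect the argument to extend to a general schema such as that of~\cite{CH}.
This would require a matching schema for HoTT, and a uniform construction of the squares used in Proposition~\ref{prop:strict}.

Our proof is classical, and it does not describe the term $a$ of Theorem~\ref{thm:main} explicitly.
A constructive version would give a translation of cubical proofs into HoTT, and it would be interesting to know how much this translation must increase their size.

\end{document}
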